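\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb,enumitem,hyperref}

\def\A{\mathcal A}
\def\X{\mathcal X}
\def\P{\mathcal P}
\def\CH{\mathsf{CH}}
\def\R{\mathsf R}
\def\EE{\mathbb E}
\def\QQ{\mathbb Q}
\def\ZZ{\mathbb Z}
\def\CC{\mathbb C}
\def\RR{\mathbb R}
\def\GL{\mathrm{GL}}
\def\Sp{\mathrm{Sp}}
\def\Sym{\mathrm{Sym}}
\def\Sat{\mathrm{Sat}}
\def\IC{\mathrm{IC}}
\def\IH{\mathrm{IH}}
\def\res{\mathrm{res}}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{theoremintro}{Theorem}
\newtheorem{question}{Question}

\title{Tautological relations on toroidal compactifications\\ of the universal abelian variety}
\author{Claude}
\date{Autonomous unpublished manuscript}

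\begin{document}
\maketitle

\begin{abstract}
We study the tautological ring of a smooth projective toroidal compactification of the $s$-fold universal abelian variety over $\A_g$, in every torus rank. The Hodge and Theta relations on the strata present this ring when $g+s\le 8$. For arbitrary $g$ and $s$ they present it in codimension at most $8$, and in torus rank at most $\min(3,g-1)$. In general, we give a necessary and sufficient condition for these relations to be complete in cohomology, in terms of self-duality and central $L$-values of cusp forms on general linear groups. The condition fails on all sufficiently fine compactifications when $g\ge2$ and $g+s\ge 9$.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $\X_g^s\to\A_g$ be the $s$-fold fiber power of the universal principally polarized abelian variety, with $g\ge1$ and $s\ge0$. Let $X$ be a toroidal compactification of $\X_g^s$ which is smooth as a stack and has projective coarse space. The tautological ring $\R^*(X)\subseteq\CH^*(X)$ is generated by the classes $\lambda_i=c_i(\EE)$, by extensions of the Theta and Poincar\'e classes, and by strict piecewise polynomials.

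On the interior, the relations among these classes are known \cite{vdG}, \cite[Theorem 43]{Ten}. Bae, Feusi, Iribar L\'opez and Molcho determined them for $s=1$ in torus rank at most one, and asked whether a description by natural generators and relations exists in general \cite[Question 4]{BFIM}. We show that the expected presentation holds in a large range, and we determine the obstruction to it in cohomology for every $X$. The obstruction is arithmetic.

\subsection{The natural relations}

Let $f:X\to\A_g^\Sat=\A_g\sqcup\dots\sqcup\A_0$ be the map to the Satake compactification. The strata over $\A_{g-r}$ have \emph{torus rank} $r$. We write $X^{\le r}$ for the open locus of torus rank at most $r$, and $F^r\R^*(X)$ for the span of the tautological classes pushed forward from strata of torus rank at least $r$.

Put $h=g-r$. Up to a finite quotient, a stratum of torus rank $r$ is a torus bundle over $\X_h^{r+s}$. For $v\in\ZZ^{r+s}$, let $\theta_v$ be the pullback of the normalized Theta class along $v:\X_h^{r+s}\to\X_h$. The \emph{natural relations} on the stratum are:
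\begin{enumerate}[label=(\alph*)]
\item Mumford's relation $c(\EE\oplus\EE^\vee)=1$, and $\lambda_i=0$ for $i\ge\max(h,1)$;
\item $\theta_v^{h+1}=0$ for all $v$.
\end{enumerate}

Imposing them leaves an explicit vector space. Let $\Lambda_h$ be the quotient of $\QQ[\lambda_1,\dots,\lambda_g]$ by (a). Set
\[
U_r=\Sym^2\QQ^r\oplus(\QQ^r\otimes\QQ^s)\ \subseteq\ Q_r=\Sym^2\QQ^{r+s},
\qquad
T_r=\Sym^*Q_r\big/\big((v^2)^{h+1}:v\in\ZZ^{r+s}\big),
\]
where $v^2$ stands for $-2\theta_v$. Near torus rank $r$, the compactification is given by a fan $\Sigma_r$ in $U_{r,\RR}^\vee$, invariant under $\Gamma_r=\GL_r(\ZZ)\ltimes\ZZ^{rs}$. Call a cone \emph{interior} if it contains a point whose quadratic form is positive definite. Let $\mathsf{PP}_r$ be the span of the Stanley--Reisner monomials whose support is an interior cone, and define the graded vector space of coinvariants
\[
C_r=\big(\mathsf{PP}_r\otimes_{\Sym^*U_r}T_r\big)_{\Gamma_r}.
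\]

\begin{theoremintro}\label{thm:span}
The natural relations extend to $\CH^*(X)$ after adding tautological terms of higher torus rank. Consequently there are surjections
\[
\Xi_r:\Lambda_{g-r}\otimes C_r\longrightarrow F^r\R^*(X)/F^{r+1}\R^*(X),\qquad 0\le r\le g.
\]
\end{theoremintro}

\subsection{Completeness}

We say that the natural relations are \emph{complete} if all $\Xi_r$ are isomorphisms. They then give a presentation of $\R^*(X)$. They are \emph{complete in cohomology} if, in addition, $\R^*(X)\to H^{2*}(X)$ is injective. We use the same terms in a fixed codimension, and on $X^{\le r}$.

\begin{theoremintro}\label{thm:complete}
For every $X$, the natural relations are complete in Chow and in cohomology:
\begin{enumerate}[label=(\alph*)]
\item on all of $X$, if $g+s\le8$;
\item in codimension at most $8$, for all $g$ and $s$;
\item on $X^{\le r}$, for all $g$ and $s$, if $r\le3$ and $r<g$.
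\end{enumerate}
\end{theoremintro}

Part (a) computes the tautological ring of every smooth projective toroidal compactification of $\A_g$ for $g\le8$, and of $\X_g$ for $g\le7$. In cohomology, the bounds in (a) and (b) and the condition $r<g$ in (c) are sharp.

\begin{theoremintro}\label{thm:fail}
If $g\ge2$ and $g+s\ge9$, there is a compactification $X_0$ such that the natural relations are incomplete in cohomology on every $X$ dominating $X_0$. For $(g,s)=(2,7)$ they are incomplete in cohomology on every $X$, in codimension $9$.
\end{theoremintro}

\subsection{The obstruction}

Theorems \ref{thm:complete} and \ref{thm:fail} follow from a statement valid for all $g$ and $s$. A dominant weight $\mu$ of $\Sp_{2n}$ gives a local system $V_\mu$ on $\A_n$ and a set of integers
\[
Y(\mu)=\{0\}\cup\{\pm(\mu_i+n+1-i):1\le i\le n\}.
\]
Let $D_a$ be the discrete series representation of $\GL_2(\RR)$ with infinitesimal character $(a,-a)$. We consider level one cuspidal automorphic representations $\tau$ of $\mathrm{PGL}_d/\QQ$, with $d$ even, such that $\tau_\infty$ is induced from $D_{a_1},\dots,D_{a_{d/2}}$ with $a_j\in\frac12+\ZZ$. The numbers $\pm a_j$ are the \emph{weights} of $\tau$.

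\begin{definition}\label{def:param}
A \emph{parameter} for $\mu$ is a formal sum
\[
\psi=[2k+1]\oplus\bigoplus_i\tau_i[2m_i],\qquad k\ge0,\quad m_i\ge1,
\]
with $\tau_i$ as above, such that $Y(\mu)$ is the disjoint union of $[-k,k]$ and the intervals $[a-m_i+\frac12,\,a+m_i-\frac12]$, taken over all $i$ and all weights $a$ of $\tau_i$. It is \emph{good} if
\begin{enumerate}[label=(\roman*)]
\item every $\tau_i$ is self-dual, and
\item $L(\frac12,\tau_i)\ne0$ whenever $m_i>k$.
\end{enumerate}
Otherwise it is \emph{bad}. Let $\mathrm{Bad}_h(\mu)$ be the set of bad parameters with $k\ge h$.
\end{definition}

The decomposition theorem for $f$ reads
\begin{equation}\label{eq:dec}
Rf_*\QQ\cong\bigoplus_{n\le g}\ \bigoplus_{\mu,\,j}M^j_{n,\mu}\otimes\IC_{\A_n^\Sat}(V_\mu)[-j].
\end{equation}
The space $C_r$ is also a space of cycles in a single fiber of $f$ over $\A_{g-r}$ (Lemma \ref{lem:fiber}). Let $K_r\subseteq C_r$ be the subspace of those which are homologous to zero in $X$.

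\begin{theoremintro}\label{thm:main}
For every $X$ and every $r$, with $h=g-r$,
\[
K_r\otimes\CC\ \cong\ \bigoplus_{h<n\le g}\ \bigoplus_{\mu,\,j}\ (M^j_{n,\mu})^\vee\otimes\CC^{\mathrm{Bad}_h(\mu)}.
\]
The natural relations on $X$ are complete in cohomology if and only if no weight $\mu$ occurring in \eqref{eq:dec} has a bad parameter.
\end{theoremintro}

The first bad parameter comes from the cusp form of weight $18$ and the local system $V_{7,7}$ on $\A_2$. In genus two, the role of central zeros is visible in the work of Harder \cite{Har} and Petersen \cite{Pet}. The same local system underlies the new cohomological relation on $\overline{\mathcal M}_{2,14}$ found by Canning, Kong, Pandharipande, Petersen, Pixton and Schmitt \cite{Six}. Grushevsky and Hulek studied \eqref{eq:dec} for $s=0$ and $g\le4$ \cite{GH}.

\subsection{Idea of the proofs}

\subsubsection{Sketch of the proof of Theorem \ref{thm:span}}

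As in \cite{BFIM}, the main tool is the rational multiplication map. Pushforward along multiplication by $2$ scales $\theta^{h+1}$ by $1/4$ modulo tautological boundary classes. This operator is integral, so $1/4$ is not an eigenvalue. The relation for $\lambda_h$ comes from Riemann--Roch, following Ekedahl and van der Geer \cite{EvdG}.

\subsubsection{Sketch of the proof of Theorem \ref{thm:main}}

The $\lambda_h$-pairing of \cite{CMOP} turns an additional relation into a relation in one fiber of $f$. By \eqref{eq:dec}, we must then decide which pure classes in a stalk of $\IC(V_\mu)$ extend to global classes.

The stalk is a weighted cohomology group of $\GL_r(\ZZ)$. An elementary count compares degree and weight in Franke's spectral sequence, and its equality cases are exactly the parameters of Definition \ref{def:param}. Good parameters give residual automorphic representations, of a type studied in \cite{Moe,JLZ}, and these provide the extensions. The idea of detecting the lowest residual class on a boundary face is due to Rohlfs and Speh \cite{RS}.

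\subsection{Future directions}

Two points are not settled here.

\begin{question}
Which elements of $K_g$ vanish in the Chow ring?
\end{question}

The conjectures of Beilinson--Bloch and Harder suggest that those attached to a simple central zero do not; see \cite[Remark 2.3]{Pet}.

\begin{question}
Are the graded pieces of the tautological cohomology always $\Lambda_{g-r}\otimes C_r/K_r$?
\end{question}

Proposition \ref{pro:lead} shows that every additional relation has a leading coefficient in some $K_r$. For $r<g$ we do not prove that every element of $K_r$ arises in this way.

\subsection{Structure of the paper}

Theorem \ref{thm:span} is proved in \S\ref{sec:nat}, and the reduction to fibers is made in \S\ref{sec:fib}. We bound the pure part of the stalks in \S\ref{sec:loc}, and construct and extend its classes in \S\ref{sec:glob}. The remaining theorems are proved in \S\ref{sec:end}.

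\subsection*{Conventions}
\begin{itemize}
\item Varieties are complex. Coefficients are rational, and complex in \S\ref{sec:loc} and \S\ref{sec:glob}.
\item Intersection complexes start in degree $0$. Intervals advance in steps of $1$.
\item $L$-functions have center $\frac12$. We write $L$ for the finite part and $\widehat L$ for the completion.
\end{itemize}

\section{Extending the natural relations}\label{sec:nat}

\subsection{Models}

Pass to the Galois cover of $X$ given by a level $3$ structure and by multiplication by $3$ on the fibers. It has the same fan and is a smooth projective variety. Its boundary has simple normal crossings, because the generators of a smooth cone are distinct modulo $3$. Statements on $X$ follow by taking invariants.

A \emph{space of genus $h$} is a connected mixed Shimura variety of neat level which is a torus torsor over an abelian scheme isogenous to some $\X_h^t$. Its \emph{Theta classes} are the linear combinations of the $\theta_v$; they include the Chern classes of the torsor. A \emph{model} is a smooth projective toroidal compactification $Z$ of such a space, with simple normal crossings boundary. Let $\mathsf D(Z)\subseteq\CH^1(Z)$ be spanned by the boundary divisors and the extensions of Theta classes.

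We use two facts from \cite[\S\S6, 7, 9]{Pink}; for the $\lambda$-classes see \cite{CMOP} or \cite[Lemma 7.1]{BFIM}.
\begin{enumerate}[label=(T\arabic*)]
\item A surjective morphism of spaces over $\A_h$ extends to a toroidal morphism of models after refining the source. It maps each closed stratum onto a closed stratum of the same genus, by a morphism of the same kind.
\item A closed stratum $W\subseteq Z$ is a model of genus at most $h$. The class $\lambda_i$ restricts to $\lambda_i$. The restriction of $\mathsf D(Z)$, together with the boundary divisors of $W$, spans $\mathsf D(W)$.
\end{enumerate}
For the last assertion, note that the new Theta classes on $W$ are Chern classes of characters of the boundary torus. They are therefore restrictions of combinations of boundary divisors.

Let $\R(Z)$ be the span of the classes $[W]\cdot P$, where $W$ is a closed stratum and $P$ is a polynomial in the $\lambda_i$ and $\mathsf D(Z)$. This is a finite-dimensional ring, and it is preserved by toroidal pullback. By (T2), $F^r\R(Z)$ is the sum of the pushforwards of $\R(W)$ over the strata of genus at most $h-r$.

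\subsection{Pushforwards}

\begin{lemma}\label{lem:push}
If $p:Z\to Z'$ is a morphism of models as in (T1), then $p_*F^r\R(Z)\subseteq F^r\R(Z')$.
\end{lemma}

\begin{proof}
By (T1) it suffices to take $r=0$. We induct on $\dim Z$, so classes from proper strata may be ignored. It remains to treat polynomials in Theta classes, and the choice of their extensions is immaterial.

If all Theta classes of $Z$ are pulled back from $Z'$, the projection formula applies. This covers generically finite morphisms and quotients by subtori. Passing to finite covers and factoring $p$, we may therefore assume that its interior is the projection
\[
\X_h\times_{\A_h}Z'^\circ\to Z'^\circ,\qquad h\ge1,
\]
where $Z'^\circ$ lies over $\X_h^t$. The Theta classes are spanned by pullbacks, the class $\theta$ of the first factor, and the Poincar\'e classes $\ell_1,\dots,\ell_t$.

Write $\equiv$ for equality modulo $\R(Z')$. Let $\phi$ be a finite self-morphism of the interior over $Z'^\circ$. Resolving it by (T1) gives
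\[
p_*(\phi^*P)\equiv\deg(\phi)\,p_*P,
\]
where $\phi^*P$ is computed on the interior. For $\phi=[2]$ we obtain $(4^a-4^h)p_*\theta^a\equiv0$. As $p_*\theta^h$ is a scalar, $p_*\theta^a\equiv0$ for all $a$.

Now take $\phi(x,y)=(x+\sum u_jy_j,y)$ with $u\in\ZZ^t$. Then $\phi^*\theta-\theta-\sum u_j\ell_j$ is a pullback from $Z'$. Induction on $a$ gives $p_*(\theta+\sum u_j\ell_j)^a\equiv0$. The coefficients in $u$ yield all monomials.
\end{proof}

\subsection{Proof of Theorem \ref{thm:span}}

\begin{proposition}\label{pro:two}
Let $Z$ be a model of genus $h\ge1$. Then $\lambda_h\in F^1\R(Z)$. If $\theta\in\mathsf D(Z)$ agrees with $\theta_v$ on the part of $Z$ over $\A_h$, then $\theta^{h+1}\in F^1\R(Z)$.
\end{proposition}

\begin{proof}
By pullback and Lemma \ref{lem:push}, it is enough to treat one morphism $\pi:Z\to B$, where $Z$ and $B$ are models of level covers of $\X_h$ and $\A_h$.

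By \cite[Theorem VI.1.1]{FC}, $R^i\pi_*\mathcal O_Z=\bigwedge^i\EE^\vee$ and $\Omega^{\log}_\pi=\pi^*\EE$. Hence $\mathrm{td}(T_\pi)=\pi^*\mathrm{td}(\EE^\vee)(1+\beta)$ with $\beta\in F^1\R(Z)$. Since $\pi_*1=0$, Grothendieck--Riemann--Roch gives
\[
\lambda_h\,\mathrm{td}(\EE)^{-1}=\mathrm{td}(\EE^\vee)\,\pi_*\beta\in F^1\R(B).
\]

For the second assertion, resolve $[2]$ by morphisms $b,n:\widetilde Z\to Z$, with $b$ birational, and put $T=n_*b^*$. This operator preserves $\R(Z)$ and $F^1\R(Z)$. We have $n^*\theta=4b^*\theta$ modulo boundary divisors and $\deg n=4^h$, so
\begin{equation}\label{eq:eig}
(4T-1)\,\theta^{h+1}\in F^1\R(Z).
\end{equation}

We claim that $4T-1$ is invertible on $\CH^*(Z)$. It is induced by an integral relative correspondence, and it is invertible on $R\pi_*\ZZ_2$ because it is $-1$ modulo $2$. The cone of its action on the constructible rational motive $\pi_*\mathbf 1$ thus has zero $2$-adic realization. The geometric fibers of $\pi$ are stratified by torsors under semi-abelian varieties. Their motives therefore lie in the thick subcategory generated by abelian varieties and Tate twists, on which realization is conservative \cite[Theorem 1.12]{Wil}. The cone vanishes at all geometric points, so it is zero \cite{CD}. This proves the claim.

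Thus $4T-1$ is bijective on the finite-dimensional space $F^1\R(Z)$ and injective on $\R(Z)$. Now \eqref{eq:eig} gives the result.
\end{proof}

For an interior cone $\sigma\in\Sigma_r$, let
\[
A_\sigma=\mathsf{PP}(\mathrm{Star}\,\sigma)\otimes_{\Sym^*U_r}T_r,
\]
where $\mathsf{PP}(\mathrm{Star}\,\sigma)$ is the Stanley--Reisner ring of the closed star. For $\sigma\subseteq\sigma'$, restriction followed by multiplication by the variables of the new rays gives a map $A_{\sigma'}\to A_\sigma$. Inspecting monomials shows that
\begin{equation}\label{eq:colim}
C_r=\big(\operatorname{colim}_\sigma A_\sigma\big)_{\Gamma_r}.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:span}]
Over $\A_h$, the closed stratum $Z_\sigma$ is a smooth projective toric bundle over $\X_h^{r+s}$. Its Stanley--Reisner relations and linear relations hold on $Z_\sigma$ modulo $F^1$. So do the natural relations, by Proposition \ref{pro:two} and \cite{EV}. We obtain surjections
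\[
\Lambda_h\otimes A_\sigma\to\R(Z_\sigma)/F^1\R(Z_\sigma)
\]
compatible with pushforward and with $\Gamma_r$. By \eqref{eq:colim} they induce $\Xi_r$.
\end{proof}

\section{Reduction to the fibers}\label{sec:fib}

Fix a general point $y\in\A_h$, with abelian variety $A_y$, and put $X_y=f^{-1}(y)$.

\begin{lemma}\label{lem:fiber}
The space $C_r$ is the $\Sp_{2h}$-invariant part of $\bigoplus_jW_{-j}H_j(X_y)$.
\end{lemma}

\begin{proof}
On the level cover, the fiber is a union of smooth projective varieties $Z_{\sigma,y}$, and their intersections are unions of varieties of the same kind. The lowest weight part of its homology is the colimit of the $H_*(Z_{\sigma,y})$ \cite[\S8.2]{Del}. The cohomology of a toric bundle is
\[
H^*(Z_{\sigma,y})=\mathsf{PP}(\mathrm{Star}\,\sigma)\otimes_{\Sym^*U_r}H^*(A_y^{r+s}).
\]
Symplectic invariant theory gives $H^*(A_y^{r+s})^{\Sp_{2h}}=T_r$ \cite{Tho}. We conclude by \eqref{eq:colim}.
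\end{proof}

The same description shows that the local systems in \eqref{eq:dec} are algebraic, and that $V_\mu$ occurs in $H^{\le j}$ of the $(g-n+s)$-th power of an abelian $n$-fold. Hence
\begin{equation}\label{eq:bounds}
M^j_{n,\mu}\ne0\quad\Longrightarrow\quad \max Y(\mu)\le g+s\quad\text{and}\quad j\ge|\mu|.
\end{equation}

\begin{proposition}\label{pro:lead}
Let $\{u_a\}$ be a homogeneous basis of $\Lambda_h$. Suppose that $\sum u_a\otimes c_a\ne0$ lies in the kernel of $\Lambda_h\otimes C_r\to H^*(X^{\le r})$. If $u_b$ has least degree among the $u_a$ with $c_a\ne0$, then $c_b\in K_r$.
\end{proposition}

\begin{proof}
For $h=0$ this is the definition of $K_g$. Let $h\ge1$. Lift each $c_a$ to a sum $\widetilde c_a$ of tautological classes from closed strata of genus $h$, and put $x=\sum u_a\widetilde c_a$. Since $x$ vanishes on $X^{\le r}$, it is a sum of pushforwards from closed strata of genus less than $h$ \cite[8.2.8]{Del}. Thus $\lambda_hx=0$ in $H^*(X)$.

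On a model of $\A_h$, the pairing $(u,u')\mapsto\int\lambda_huu'$ on $\Lambda_h$ is perfect \cite{vdG}. Let $u_b^*$ be the dual basis element. When $c_a\ne0$, the class $\lambda_hu_b^*u_a$ on this model vanishes unless $a=b$. For $a=b$ it is a nonzero multiple of the point class. Therefore $\lambda_hu_b^*x$ is a nonzero multiple of the image of $c_b\in H_*(X_y)$.
\end{proof}

Give $V_\mu$ weight zero. For $n\ge h$, define the \emph{pure invariant stalk}
\[
\P_h(\mu)=\bigoplus_i\Big(\mathrm{Gr}^W_i\,\mathcal H^i\big(\IC_{\A_n^\Sat}(V_\mu)\big)_y\Big)^{\Sp_{2h}}.
\]
The decomposition \eqref{eq:dec} holds for Hodge modules, with the appropriate Tate twists. By Lemma \ref{lem:fiber},
\begin{equation}\label{eq:K}
K_r\cong\bigoplus_{n>h}\ \bigoplus_{\mu,\,j}(M^j_{n,\mu})^\vee\otimes
\ker\Big(\P_h(\mu)^\vee\to\IH^*(\A_n^\Sat,V_\mu)^\vee\Big).
\end{equation}
The terms with $n=h$ are absent, since invariant sections of $V_\mu$ extend.

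\section{The pure part of local intersection cohomology}\label{sec:loc}

In this section and the next, $\mu$ is a dominant weight of $\Sp_{2g}$, $Y=Y(\mu)$, and $r=g-h\ge1$.

\subsection{Weighted cohomology}

Consider the subsets $B\subset Y$ with
\[
Y=B\sqcup(-B)\sqcup[-h,h],\qquad S(B):=\sum_{x\in B}x\ge0.
\]
Let $\nu$ be the number of negative elements of $B$. Let $N$ be the number of unordered pairs $\{x,y\}$ in $B$ with $x+y<0$. Here and below, $x=y$ is allowed in an unordered pair. Put
\[
q(B)=N+2h\nu,\qquad w(B)=rh+\binom{r+1}2-S(B).
\]
Let $\mathfrak n$ be the nilradical of the parabolic with Levi $\GL_r\times\Sp_{2h}$. By Kostant's theorem, each $B$ labels a constituent $F_B\subseteq H^{q(B)}(\mathfrak n,V_\mu)$ on which $\Sp_{2h}$ acts trivially: the set $B$ consists of the first $r$ coordinates of a Weyl translate of $\mu+\rho$.

By Goresky--Harder--MacPherson \cite[\S\S22, 23]{GHM},
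\begin{equation}\label{eq:stalk}
\mathcal H^i(\IC(V_\mu))_y^{\Sp_{2h}}=\bigoplus_BW\!H^{i-q(B)}(\GL_r(\ZZ),F_B).
\end{equation}
The summand indexed by $B$ has Hodge weight $w(B)$ \cite{LR}. The weighted cohomology $W\!H$ retains the normalized exponents whose partial sums are all nonpositive. On $\mathrm{SL}_r$, this is a bound by the dominant weight $S(B)\varpi_{r-1}$.

For a dominant bound, Nair \cite[Theorem A]{Nair} and Franke \cite[Theorems 14, 16, 19]{Fra} identify $W\!H$ with the relative Lie algebra cohomology of the automorphic forms satisfying the bound. It splits according to cuspidal support, and Franke's filtration gives a spectral sequence converging to it. We spell out its first page, using the description of the discrete spectrum of $\GL_r$ in \cite{MW89} and of its cohomological members in \cite{Speh}; see also \cite[\S5]{FS}.

A \emph{block} is a pair $(\tau,[t^-,t^+])$. Here $\tau$ is a level one cuspidal representation of some $\mathrm{PGL}_d$, $d\ge1$, which is tempered at infinity with distinct weights symmetric about $0$. The block stands for the twisted Speh representation with cuspidal support $\tau|\cdot|^{-t}$, $t\in[t^-,t^+]$. Its \emph{center} is $(t^-+t^+)/2$.

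The terms of the first page are indexed by sequences of blocks with nonnegative, weakly increasing centers, up to permuting blocks with equal centers, such that
\[
B=\bigsqcup_iB_i,\qquad B_i=\{a+t:\ a\text{ a weight of }\tau_i,\ t\in[t_i^-,t_i^+]\}.
\]
Write $x=a(x)+t(x)$ accordingly. Let $b_i$ be the number of unordered pairs in $B_i$ with $a(x)+a(y)<0$. The term lies in degrees at least
\[
e=\sum_ib_i+\sum_{i<j}\#\{(x,y)\in B_i\times B_j:x<y\}.
\]
Its degree $e$ part is the tensor product of the cohomology groups of the blocks in degrees $b_i$. Each factor has dimension one if $d$ is even. If $d=1$, it has dimension one when its coefficient system is trivial on the integral points of the Levi factor, and is zero otherwise.

\subsection{The key count}

\begin{lemma}\label{lem:count}
Every term satisfies $q(B)+e\ge w(B)$. Equality holds exactly when the blocks are
\[
(\tau_i,[\tfrac12,m_i-\tfrac12])\qquad\text{and}\qquad(1,[h+1,k])
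\]
for a parameter $\psi$ for $\mu$ with $k\ge h$. The last block is omitted if $k=h$.
\end{lemma}

\begin{proof}
For $x=a+t\in B$, put $x'=-a+t$. This is an involution of each $B_i$, and $2t=x+x'$ is an integer. All $t$ are positive. Otherwise a block with nonnegative center would contain both $t$ and $-t$, and $B$ would meet $-B$.

Since $x+x'>0$, we have
\[
2S(B)=\sum_{x\in B}\#(-x',x].
\]
We sort the integers in these intervals, with multiplicity. Let $G$ be the number lying outside $Y$.

An interval contains $[-h,h]$ if $x$ and $x'$ are both positive, and misses it otherwise. This contributes $(2h+1)(r-2\nu)$.

Let $O^+$ and $O^-$ count the ordered pairs in $B$ with positive and negative sum. Elements of $B$ contribute $\binom{r+1}2-O^-$, and elements of $-B$ contribute $O^+-\binom{r+1}2$. We have $O^++O^-=r^2$ and $O^-=2N-\nu$. Hence
\[
2S(B)=G+(2h+1)(r-2\nu)+r^2-4N+2\nu,
\]
which gives
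\begin{equation}\label{eq:defect}
q(B)+e-w(B)=\tfrac12G+(e-N).
\end{equation}

Inside a block, $x+y<0$ implies $a(x)+a(y)<0$. For $i<j$, the substitution $y\mapsto y'$ matches the pairs in $B_i\times B_j$ of negative sum with the pairs satisfying $x<-y'$. These satisfy $x<y$. Thus $N\le e$, and the inequality follows.

Assume equality. For a weight $a$ of $\tau_i$, put $J_{i,a}=[a-t_i^+,a+t_i^+]$. The vanishing of $G$ and equality in the two comparisons above give:
\begin{enumerate}[label=(\roman*)]
\item $J_{i,a}\subseteq Y$;
\item for fixed $i$, the intervals $J_{i,a}$ are disjoint;
\item for $i<j$, no $J_{j,a}$ meets $\pm B_i$.
\end{enumerate}

Consider the gap $(a-t_i^-,a+t_i^-)$ inside $J_{i,a}$. By (ii) and (iii), it misses $\pm B_j$ for $j\le i$. Suppose that it meets some $J_{j,\widetilde a}$ with $j>i$. The two integers bounding the gap lie in $\pm B_i$, so (iii) forces $J_{j,\widetilde a}$ to lie inside the gap. Then $t_j^+<t_i^-$, contrary to the order of the centers.

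By (i), every gap is therefore empty or equal to $[-h,h]$. In the first case $t_i^-=\frac12$, so the weights are half-integral and $d$ is even. In the second case $t_i^-=h+1$, and all gaps of this block are nonempty. Its only weight is then $0$, and $\tau_i=1$. The blocks thus form a parameter.

Conversely, for a parameter the intervals partition $Y$. Then $G=0$ and both comparisons are equalities.
\end{proof}

\begin{corollary}\label{cor:upper}
The dimension of $\P_h(\mu)$ is at most the number of parameters for $\mu$ with $k\ge h$.
\end{corollary}

\section{Extending the local classes}\label{sec:glob}

\subsection{Restriction to faces}

Fix a parameter $\psi$ for $\mu$. Its \emph{layers} are
\[
\tau_i|\cdot|^{-t}\quad(t\in[\tfrac12,m_i-\tfrac12]),\qquad |\cdot|^{-t}\quad(t\in[1,k]).
\]
They determine $\psi$. Let $B$ be the associated set for $h=0$. The intervals of $\psi$ are disjoint, so $x+y<0$ if and only if $a(x)+a(y)<0$. The pure degree attached to $\psi$ is therefore
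\[
R=2N=\#\big\{\{x,y\}\subseteq B:a(x)+a(y)\ne0\big\}.
\]

An ordering $o$ of the layers determines a standard parabolic $P_o$ inside the Siegel parabolic. Let $I_o$ be the space of level one automorphic forms induced from the layers in this order, allowing polynomial factors in the logarithms of the determinants. Write $\mathfrak g=\mathfrak k\oplus\mathfrak p$ for the complexified Cartan decomposition of $\mathfrak{sp}_{2g}$, and $K=\mathrm U(g)$.

The group $H^R(\mathfrak g,K;I_o\otimes V_\mu)$ is a direct summand of $H^R(P_o(\ZZ),V_\mu)$. Restriction and projection define a map $\res_o$ to it from the stalk at $\A_0$, and hence from $\IH^R(\A_g^\Sat,V_\mu)$. On automorphic cocycles, $\res_o$ is a component of the constant term.

\begin{lemma}\label{lem:K}
For $j<R$ we have $\mathrm{Hom}_K(\bigwedge^j\mathfrak p,I_o\otimes V_\mu)=0$. Hence an embedding of a $(\mathfrak g,K)$-module in $I_o$ is injective on cohomology in degree $R$.
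\end{lemma}

\begin{proof}
At infinity, $I_o$ is induced from factors $D_a$ and characters. Each $D_a$ gives a subgroup $\mathrm{SO}(2)\subset K$, and has $\mathrm{SO}(2)$-weights $\pm(2a+1),\pm(2a+3),\dots$. Let $\eta\in\mathfrak k$ be the sum over these factors of $a$ times the standard generator. On every $K$-type of $I_o$, the element $\eta$ has an eigenvalue at least
\[
E=\sum a(2a+1),
\]
where the sum runs over the factors $D_a$ of all layers.

The coordinates $\eta_i$ of $\eta$ are the numbers $a(x)$, $x\in B$. The sums of its positive eigenvalues on $\mathfrak p$ and on $\mathfrak k$ are
\[
E_{\mathfrak p}=\sum_{i\le j}|\eta_i+\eta_j|,\qquad E_{\mathfrak k}=\sum_{i<j}|\eta_i-\eta_j|.
\]
The coordinates are symmetric about $0$, so $E_{\mathfrak p}-E_{\mathfrak k}=\sum|\eta_i|=2\sum a$.

Each factor $D_a|\cdot|^{-t}$ accounts for the two entries $a\pm t$ of $\mu+\rho$. The largest eigenvalue of $\eta$ on $V_\mu$ is thus $2\sum a^2-\frac12(E_{\mathfrak p}+E_{\mathfrak k})$. Adding $E_{\mathfrak p}$, we see that its largest eigenvalue on $\bigwedge^*\mathfrak p\otimes V_\mu^\vee$ is exactly $E$. It is attained only by using all positive eigenvectors in $\mathfrak p$, and there are $R$ of them.
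\end{proof}

We use three known facts.
\begin{enumerate}[label=(A\arabic*)]
\item Take two factors $D_a|\cdot|^t$, or one such factor and a character, whose exponents are strictly nested. The representation they induce is irreducible, and the normalized operator exchanging them is holomorphic and invertible \cite[I.6]{MW89}. This applies to factors from different intervals of $\psi$.
\item Let $J_\psi$ be the Langlands quotient of the representation of $\Sp_{2g}(\RR)$ induced from the layers with their exponents made positive. It is the module $A_{\mathfrak q}(\mu)$, where $\mathfrak q$ is defined by $\eta$ and has Levi $\Sp_{2k}(\RR)\times\prod\mathrm U(m_i,m_i)$. Thus $H^R(\mathfrak g,K;J_\psi\otimes V_\mu)\ne0$ \cite[Theorems 5.5 and 6.16]{VZ}.
\item For real $z$ with $z\le0$ or $z\ge1$, the value $\widehat L(z,\tau\times\tau')$ is finite and nonzero, apart from simple poles at $0$ and $1$ when $\tau'=\tau^\vee$ \cite{JS,Sha}.
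\end{enumerate}

\subsection{A basis of the pure stalk}

Call an ordering \emph{admissible} if it lists the layers block by block, with increasing exponents inside each block, and places every $\tau_i$-block with $m_i\le k$ before the block of characters.

\begin{proposition}\label{pro:xi}
In the stalk at $\A_0$, the part of degree $R$ whose cuspidal support consists of the layers of $\psi$ is a line $\CC\xi_\psi$. For every admissible $o$, we have $\res_o(\xi_\psi)\ne0$.
\end{proposition}

\begin{proof}
Let $\Pi$ be the representation of $\GL_g$ induced from the full blocks, ordered by their centers $m_i/2$ and $(k+1)/2$. In case of a tie, put the block of characters first. The blocks preceding it are then exactly those with $m_i\le k$.

Every other term with this cuspidal support subdivides some block. Hence $\Pi$ lies in the smallest step of Franke's filtration, and its Eisenstein series are holomorphic at the point in question.

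The coefficient system on the block of characters is $\det^{k+u-g}$, where $u$ is the total size of the preceding blocks. Both $u$ and $g-k$ are even, so it is trivial on $\GL_k(\ZZ)$. Thus $\Pi$ contributes a line of cocycles in total degree $R$. By Lemma \ref{lem:count}, this cuspidal support contributes nothing in lower degree and nothing else in degree $R$. This proves the first assertion.

Let $o$ be admissible. The corresponding constant term on $\Pi$ is the composite of the constant terms of the Speh blocks, which are injective, and the intertwining operator that reorders the blocks. Factor this operator into exchanges of layers. By (A1), on level one vectors it is an invertible operator times a product of ratios of completed $L$-functions.

For two blocks $\tau_i$ and $\tau_j$, all arguments are integers and $\tau_i\not\cong\tau_j$. The ratio is finite and nonzero by (A3). The only other exchange moves a block with $m_i>k$ to the left of the characters. Its ratio telescopes to
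\[
\prod_{t\in[\frac12,\,m_i-\frac12]}\frac{\widehat L(z+t-k,\tau_i^\vee)}{\widehat L(z+t,\tau_i^\vee)}
\qquad\text{at }z=0.
\]
The central point occurs once in the numerator and once in the denominator, so this too is finite and nonzero.

The constant term therefore embeds in $I_o$ the module induced from $\Pi$ to $\Sp_{2g}$. By Shapiro's lemma, $\xi_\psi$ is the degree $R$ class of that module. We conclude by Lemma \ref{lem:K}.
\end{proof}

Choose an admissible $o$ with the characters last. Let $\rho_\psi$ be $\res_o$ followed by a linear form, normalized by $\rho_\psi(\xi_\psi)=1$. For $\psi'\ne\psi$ we have $\rho_\psi(\xi_{\psi'})=0$, as the cuspidal supports differ.

\begin{corollary}\label{cor:basis}
The forms $\rho_\psi$ with $k\ge h$ induce a basis of $\P_h(\mu)^\vee$.
\end{corollary}

\begin{proof}
If $k\ge h$, the ordering ends with $|\cdot|^{-h},\dots,|\cdot|^{-1}$. This is the component of degree zero, with trivial coefficients, along $\Sp_{2h}$. Hence $\res_o$ factors through the invariants of the stalk at a nearby point of $\A_h$. The relevant summand of \eqref{eq:stalk} has weight $R$, so $\rho_\psi$ factors through $\P_h(\mu)$. These forms are independent, and Corollary \ref{cor:upper} shows that they span.
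\end{proof}

\subsection{Good parameters}

\begin{proposition}\label{pro:good}
If $\psi$ is good, there is a class $x\in\IH^R(\A_g^\Sat,V_\mu)$ with $\rho_\psi(x)\ne0$ and $\rho_{\psi'}(x)=0$ for $\psi'\ne\psi$.
\end{proposition}

\begin{proof}
We construct a square-integrable level one automorphic representation $\pi$ with $\pi_\infty=J_\psi$, all of whose cuspidal constant terms lie in the spaces $I_o$. If $\psi=[2k+1]$, take the trivial representation.

Otherwise fix $i$, and write $\tau=\tau_i$, $m=m_i$ and $z_0=m-\frac12$. Lowering $m_i$ by one gives a good parameter for a smaller group; denote its integers by $m'_j$. Let $\pi'$ be the representation given by induction. Consider the Eisenstein series $E(z)$ induced from $\tau|\cdot|^z\otimes\pi'$. On level one vectors, its intertwining operator is $c(z)M_\infty(z)$, where
\[
c(z)=\frac{L(z-k,\tau)}{L(z+k+1,\tau)}\cdot
\frac{L(2z,\tau,\wedge^2)}{L(2z+1,\tau,\wedge^2)}\cdot
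\prod_{m_j'\ge1}\frac{L(z-m_j'+\frac12,\tau\times\tau_j)}{L(z+m_j'+\frac12,\tau\times\tau_j)}.
\]

At $z_0$, all denominators are absolutely convergent. If $m\ge2$, the factor $j=i$ has a pole. If $m=1$, the exterior square factor has a pole. Indeed, $\tau$ is self-dual and its archimedean parameter is not orthogonal, so $\tau$ is symplectic \cite{CKPSS,GRS}.

No other numerator vanishes. For $m\ge2$ the exterior square factor converges absolutely. The remaining ones are $L(m-k-\frac12,\tau)$ and $L(m-m_j,\tau\times\tau_j)$ for $j\ne i$. Disjointness of the intervals gives
\[
|a|\ge k+m+\tfrac12,\qquad |a\pm a'|\ge m+m_j
\]
for weights $a$ of $\tau$ and $a'$ of $\tau_j$. The Gamma factors are therefore finite at these points. By (A3), a zero could occur only when $m=k+1$ and $L(\frac12,\tau)=0$, which goodness excludes.

The unnormalized operator $M_\infty(z)$ does not vanish identically at any point, as one sees on sections supported in the open cell. Hence $E(z)$ has a pole at $z_0$.

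The cuspidal constant terms of $E(z)$ arise by inserting $\tau|\cdot|^{z}$ or $\tau|\cdot|^{-z}$ into those of $\pi'$ \cite[II.1.7]{MW95}. Those containing $\tau|\cdot|^{z}$ involve only operators on general linear groups, which move it past layers $\tau'|\cdot|^{-t}$. For $z+t>0$, such an operator has a pole only if $\tau'\cong\tau$ and $z+t=1$ \cite{MW89}. If $\tau'\cong\tau$, then $z_0+t\ge2$. So these terms are holomorphic at $z_0$.

The leading Laurent coefficient of $E(z)$ thus has only negative exponents, and is square-integrable \cite[I.4.11]{MW95}. Let $\pi$ be an irreducible summand of its image. Then $\pi_\infty$ is a quotient of the representation induced from $\tau_\infty|\cdot|^{z_0}$ and the standard module of $\pi'_\infty$. By (A1), this is the standard module of $J_\psi$. Hence $\pi_\infty=J_\psi$, and the construction is complete.

Intersection cohomology is the relative Lie algebra cohomology of the discrete spectrum \cite{BC,Loo,SS}. By (A2), $\pi$ gives a nonzero class $x$ of degree $R$. Some constant term embeds $\pi$ in some $I_o$, so $\res_o(x)\ne0$ by Lemma \ref{lem:K}. By Proposition \ref{pro:xi}, the image of $x$ in the stalk at $\A_0$ has a nonzero $\xi_\psi$-component. Thus $\rho_\psi(x)\ne0$. The other forms vanish on $x$, because the constant terms of $\pi$ involve only the layers of $\psi$.
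\end{proof}

\subsection{Bad parameters}

\begin{proposition}\label{pro:bad}
If $\rho_\psi$ is nonzero on $\IH^R(\A_g^\Sat,V_\mu)$, then $\psi$ is good.
\end{proposition}

\begin{proof}
Choose a class $x$ with $\rho_\psi(x)\ne0$ in the cohomology of an irreducible discrete representation $\pi$. Then $\pi$ has a nonzero constant term in $I_o$. Its Satake parameters are those of the layers, their duals, and $1$.

Since $\pi$ is unitary, these parameters are invariant under Hermitian duality. By Jacquet--Shalika \cite{JS}, the set $\{\tau_i\}$ is stable under $\tau\mapsto\tau^\vee$. Duality preserves weights, and different $\tau_i$ have different weights. So each $\tau_i$ is self-dual.

Now suppose that $m_i>k$, and let $\tau=\tau_i$ be a representation of $\mathrm{PGL}_d$. There is an admissible ordering $o$ with this block last. Its last layer is $\tau|\cdot|^{-1/2}$. By Proposition \ref{pro:xi}, $\res_o(x)\ne0$.

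Factor this restriction through the parabolic with Levi $\GL_{g-d}\times\Sp_{2d}$, and apply the Kostant and K\"unneth decompositions. We obtain a class in the cohomology of $\Sp_{2d}(\ZZ)$ whose restriction to the Siegel face has a nonzero component of type $\tau|\cdot|^{-1/2}$. This class has the lowest degree possible for that component, namely $d^2/2$.

The automorphic forms with this cuspidal support are the Laurent coefficients at $z=\frac12$ of the Eisenstein series induced from $\tau|\cdot|^z$ \cite[Theorem 1.4]{FS}. Suppose that these series were holomorphic there. The cohomology would then be that of the representation induced from $\tau|\cdot|^{1/2}$, with its derivatives. Its Kostant length is $d^2/4+d/2$, and the cohomology of $\tau$ starts in degree $d^2/4$. It would therefore vanish in degree $d^2/2$, a contradiction.

So the Eisenstein series has a pole. Since $\tau$ is cuspidal, its intertwining operator has a pole as well. The archimedean operator converges at $\frac12$, because $\tau_\infty$ is tempered. Hence $L(z,\tau)L(2z,\tau,\wedge^2)$ has a pole at $\frac12$. The pole of the second factor is simple, so $L(\frac12,\tau)\ne0$.
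\end{proof}

Corollary \ref{cor:basis} and Propositions \ref{pro:good} and \ref{pro:bad} combine as follows.

\begin{theorem}\label{thm:ker}
The kernel of $\P_h(\mu)^\vee\to\IH^*(\A_g^\Sat,V_\mu)^\vee$ has basis $\{\rho_\psi:\psi\in\mathrm{Bad}_h(\mu)\}$.
\end{theorem}

\section{The tautological ring}\label{sec:end}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The formula follows from \eqref{eq:K} and Theorem \ref{thm:ker}.

If no bad parameter occurs, all $K_r$ vanish. By Proposition \ref{pro:lead}, every map $\Lambda_{g-r}\otimes C_r\to H^*(X^{\le r})$ is injective. These maps factor through the surjections $\Xi_r$. So the $\Xi_r$ are isomorphisms, and $\R^*(X)$ injects into cohomology.

If a bad parameter occurs, then $K_g\ne0$. Since $K_g$ is the kernel of $C_g\to F^g\R^*(X)\to H^*(X)$, the relations are incomplete in cohomology.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:complete}]
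By Chenevier--Lannes \cite[Theorem F]{CL}, the only $\tau$ as in Definition \ref{def:param} with all weights at most $15/2$ come from the modular forms $\Delta$ and $\Delta E_4$. Both are self-dual. Both forms are positive on the imaginary axis, so their central values are nonzero. A bad parameter therefore has a weight $a\ge17/2$, and its set $B$ contains the element $a+\frac12\ge9$.

For (a), \eqref{eq:bounds} gives $\max Y(\mu)\le8$. No bad parameter occurs, and Theorem \ref{thm:main} applies.

For (b), we compute the degree $c$ in $C_r$ of the summand $(M^j_{n,\mu})^\vee\otimes\rho_\psi$. It lies in $H_{j+w(B)}(X_y)$, where $w(B)=\dim\A_n-\dim\A_h-S(B)$. Therefore
\[
2c=2\dim X-2\dim\A_h-j-w(B)=j^*+\dim\A_n-\dim\A_h+S(B),
\]
with $j^*=2\dim X-2\dim\A_n-j$. Verdier duality gives $M^{j^*}_{n,\mu}\ne0$, so $j^*\ge|\mu|$ by \eqref{eq:bounds}. Since $|\mu|+\dim\A_n-\dim\A_h=\sum_{x\in B}|x|$, we obtain
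\begin{equation}\label{eq:codim}
c=\frac{j^*-|\mu|}2+\sum_{x\in B,\ x>0}x.
\end{equation}
For a bad parameter this is at least $9$. Thus every $K_r$ vanishes in degrees at most $8$, and Proposition \ref{pro:lead} proves (b).

For (c), let $r'\le r$ and $h=g-r'\ge1$. Take a parameter for $\Sp_{2n}$ with $n\le g$ and $k\ge h$, and let $\tau_i$ be a representation of $\mathrm{PGL}_{d_i}$. Then $\sum d_im_i=n-k\le3$. There is at most one $\tau_i$, and it has $d_i=2$ and $m_i=1\le k$. Representations of $\mathrm{PGL}_2$ are self-dual, so the parameter is good. Hence $K_{r'}=0$ for all $r'\le r$, and Proposition \ref{pro:lead} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:fail}]
Let $\tau$ correspond to the cusp form of weight $18$. Its weights are $\pm17/2$, and its functional equation has sign $-1$. Thus $[1]\oplus\tau[2]$ is a bad parameter for $\mu=(7,7)$. The representation $V_{7,7}$ occurs in $H^{14}(A^t)$ for an abelian surface $A$ and every $t\ge7$.

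If $g=2$, this shows that $M^{14}_{2,(7,7)}\ne0$ for every $X$. For $s=7$ we have $j^*=14$ and $B=\{9,-8\}$, so \eqref{eq:codim} gives codimension $9$.

If $g\ge3$, choose a compactification with a maximal cone of $\Sigma_{g-2}$ whose stabilizer is contained in $\{\pm1\}$. A barycentric subdivision has this property. The stratum $Z$ of this cone is closed in the locus of torus rank at most $g-2$. It has codimension at least two, and is $\X_2^{g+s-2}$ up to the action of $\pm1$.

Let $X_0$ be a smooth projective refinement which, over that locus, is the blowup along $Z$. The blowup formula shows that $\IC_{\A_2^\Sat}(V_{7,7})$ occurs in \eqref{eq:dec} for $X_0$. It then occurs for every $X$ dominating $X_0$, and Theorem \ref{thm:main} completes the proof.
\end{proof}

\begin{thebibliography}{CKPSS04}

\bibitem[BFIM26]{BFIM} Y.~Bae, J.~Feusi, A.~Iribar L\'opez, and S.~Molcho. Weight decomposition for toroidal abelian fibrations. arXiv:2608.14337.

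\bibitem[BC83]{BC} A.~Borel and W.~Casselman. $L^2$-cohomology of locally symmetric manifolds of finite volume. \emph{Duke Math. J.} 50, 1983.

\bibitem[C+26a]{Ten} S.~Canning, L.~Drakengren, J.~Feusi, D.~Holmes, A.~Iribar L\'opez, D.~Nesterov, D.~Oprea, R.~Pandharipande, J.~Schmitt, and Z.~Sun. Torelli loci, product cycles, and the homomorphism conjecture for $\A_g$. arXiv:2601.04353.

\bibitem[C+26b]{Six} S.~Canning, B.~Kong, R.~Pandharipande, D.~Petersen, A.~Pixton, and J.~Schmitt. A new tautological relation on $\overline{\mathcal M}_{2,14}$ in cohomology. arXiv:2611.17536.

\bibitem[CMOP25]{CMOP} S.~Canning, S.~Molcho, D.~Oprea, and R.~Pandharipande. Tautological projection for cycles on the moduli space of abelian varieties. \emph{Algebr. Geom.} 12, 2025.

\bibitem[CL19]{CL} G.~Chenevier and J.~Lannes. \emph{Automorphic forms and even unimodular lattices}. Springer, 2019.

\bibitem[CD19]{CD} D.-C.~Cisinski and F.~D\'eglise. \emph{Triangulated categories of mixed motives}. Springer, 2019.

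\bibitem[CKPSS04]{CKPSS} J.~Cogdell, H.~Kim, I.~Piatetski-Shapiro, and F.~Shahidi. Functoriality for the classical groups. \emph{Publ. Math. IH\'ES} 99, 2004.

\bibitem[Del74]{Del} P.~Deligne. Th\'eorie de Hodge III. \emph{Publ. Math. IH\'ES} 44, 1974.

\bibitem[EvdG05]{EvdG} T.~Ekedahl and G.~van der Geer. Cycles representing the top Chern class of the Hodge bundle on the moduli space of abelian varieties. \emph{Duke Math. J.} 129, 2005.

\bibitem[EV02]{EV} H.~Esnault and E.~Viehweg. Chern classes of Gauss--Manin bundles of weight 1 vanish. \emph{$K$-Theory} 26, 2002.

\bibitem[FC90]{FC} G.~Faltings and C.-L.~Chai. \emph{Degeneration of abelian varieties}. Springer, 1990.

\bibitem[Fra98]{Fra} J.~Franke. Harmonic analysis in weighted $L_2$-spaces. \emph{Ann. Sci. \'Ec. Norm. Sup.} 31, 1998.

\bibitem[FS98]{FS} J.~Franke and J.~Schwermer. A decomposition of spaces of automorphic forms, and the Eisenstein cohomology of arithmetic groups. \emph{Math. Ann.} 311, 1998.

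\bibitem[GRS11]{GRS} D.~Ginzburg, S.~Rallis, and D.~Soudry. \emph{The descent map from automorphic representations of $\GL(n)$ to classical groups}. World Scientific, 2011.

\bibitem[GHM94]{GHM} M.~Goresky, G.~Harder, and R.~MacPherson. Weighted cohomology. \emph{Invent. Math.} 116, 1994.

\bibitem[GH17]{GH} S.~Grushevsky and K.~Hulek. The intersection cohomology of the Satake compactification of $\A_g$ for $g\le4$. \emph{Math. Ann.} 369, 2017.

\bibitem[Har93]{Har} G.~Harder. \emph{Eisensteinkohomologie und die Konstruktion gemischter Motive}. Lecture Notes in Math. 1562, Springer, 1993.

\bibitem[JS81]{JS} H.~Jacquet and J.~Shalika. On Euler products and the classification of automorphic representations I, II. \emph{Amer. J. Math.} 103, 1981.

\bibitem[JLZ13]{JLZ} D.~Jiang, B.~Liu, and L.~Zhang. Poles of certain residual Eisenstein series of classical groups. \emph{Pacific J. Math.} 264, 2013.

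\bibitem[Loo88]{Loo} E.~Looijenga. $L^2$-cohomology of locally symmetric varieties. \emph{Compositio Math.} 67, 1988.

\bibitem[LR91]{LR} E.~Looijenga and M.~Rapoport. Weights in the local cohomology of a Baily--Borel compactification. \emph{Proc. Sympos. Pure Math.} 53, 1991.

\bibitem[Moe08]{Moe} C.~M\oe glin. Formes automorphes de carr\'e int\'egrable non cuspidales. \emph{Manuscripta Math.} 127, 2008.

\bibitem[MW89]{MW89} C.~M\oe glin and J.-L.~Waldspurger. Le spectre r\'esiduel de $\GL(n)$. \emph{Ann. Sci. \'Ec. Norm. Sup.} 22, 1989.

\bibitem[MW95]{MW95} C.~M\oe glin and J.-L.~Waldspurger. \emph{Spectral decomposition and Eisenstein series}. Cambridge University Press, 1995.

\bibitem[Nai99]{Nair} A.~Nair. Weighted cohomology of arithmetic groups. \emph{Ann. of Math.} 150, 1999.

\bibitem[Pet15]{Pet} D.~Petersen. Cohomology of local systems on the moduli of principally polarized abelian surfaces. \emph{Pacific J. Math.} 275, 2015.

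\bibitem[Pin90]{Pink} R.~Pink. \emph{Arithmetical compactification of mixed Shimura varieties}. Bonner Math. Schriften 209, 1990.

\bibitem[RS11]{RS} J.~Rohlfs and B.~Speh. Pseudo Eisenstein forms and the cohomology of arithmetic groups III: residual cohomology classes. In \emph{On certain $L$-functions}, Clay Math. Proc. 13, 2011.

\bibitem[SS90]{SS} L.~Saper and M.~Stern. $L_2$-cohomology of arithmetic varieties. \emph{Ann. of Math.} 132, 1990.

\bibitem[Sha81]{Sha} F.~Shahidi. On certain $L$-functions. \emph{Amer. J. Math.} 103, 1981.

\bibitem[Spe83]{Speh} B.~Speh. Unitary representations of $\GL(n,\RR)$ with non-trivial $(\mathfrak g,K)$-cohomology. \emph{Invent. Math.} 71, 1983.

\bibitem[Tho07]{Tho} G.~Thompson. Skew invariant theory of symplectic groups, pluri-Hodge groups and 3-manifold invariants. \emph{Int. Math. Res. Not.}, 2007.

\bibitem[vdG99]{vdG} G.~van der Geer. Cycles on the moduli space of abelian varieties. In \emph{Moduli of curves and abelian varieties}, Vieweg, 1999.

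\bibitem[VZ84]{VZ} D.~Vogan and G.~Zuckerman. Unitary representations with non-zero cohomology. \emph{Compositio Math.} 53, 1984.

\bibitem[Wil15]{Wil} J.~Wildeshaus. On the interior motive of certain Shimura varieties: the case of Picard surfaces. \emph{Manuscripta Math.} 148, 2015.

\end{thebibliography}
\end{document}
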